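# The optimal summability exponent for Schrödinger densities on tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aïssiou, Jakobson and Macià proved that the space-time Fourier coefficients of $|e^{it\Delta}u|^2$ on $\mathbb T^d$ are bounded in $\ell^{d+1}$ by $C_d\|u\|_2^2$. For $d\ge3$ we lower the exponent to the optimal value $(d+2)/2$, with no loss at the endpoint. This determines the admissible exponents in every dimension. The estimate holds for arbitrary real frequencies and in the Lorentz space $\ell^{(d+2)/2,1}$.

## 1. Introduction

For $u\in L^2(\mathbb T^d)$ write $|e^{it\Delta}u(x)|^2=\sum b_u(l,s)e^{i(l\cdot x+st)}$. We ask for which $q$
$$\|b_u\|_{\ell^q(\mathbb Z^{d+1})}\le C\|u\|_{L^2}^2\qquad\text{for all }u.\tag{1}$$

**Previous results.** Bourgain [Bo] proved (1) for $d=1$, $q=2$. Aïssiou, Jakobson and Macià [AJM] proved it for $q=d+1$. To my knowledge this has remained the best uniform exponent for $d\ge3$.

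Strichartz estimates give further information, because $\|b_u\|_q\le\|e^{it\Delta}u\|_{2q'}^2$ for $q\ge2$.

- For $d\ge2$, Bourgain–Demeter decoupling [BD] gives $q=(d+2)/2$ with a loss $N^\varepsilon$, for frequencies at most $N$.
- For $d=2$, Herr and Kwak [HK] give $q=2$ with a loss $(\log\#\operatorname{supp}\hat u)^{1/2}$. Jing and Wu [JW] prove related energy bounds on algebraic surfaces.
- Bourgain conjectured lossless $L^p$ estimates for $p<2(d+2)/d$. This was recently proved for $d=1$ [DFGGL], and is listed as open for $d\ge2$ in [WX]. For $d\geq2$ it would give (1) for $q>(d+2)/2$, but not the endpoint.

**Theorem 1.** *Inequality (1) holds if and only if $q\in\mathcal Q_d$, where*
$$\mathcal Q_1=[2,\infty],\qquad \mathcal Q_2=(2,\infty],\qquad \mathcal Q_d=\left[\tfrac{d+2}2,\infty\right]\quad(d\ge3).$$

The main new assertion is sufficiency for $d\ge3$. The case $d=1$ is known, and $d=2$ can also be deduced from [HK] and Lemma 4 below.

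We prove a stronger estimate. Let $\Phi(x)=(x,|x|^2)$. For square-summable functions $f,f'$ on $\mathbb R^d$ (with counting measure), put
$$b(z)=\sum_{\Phi(x')-\Phi(x)=z}f(x)f'(x').$$
Let $b^*(1)\ge b^*(2)\ge\cdots$ be the decreasing rearrangement of $|b|$.

**Theorem 2.** *Let $d\ge3$ and $q=(d+2)/2$, or let $d=2$ and $2<q<\infty$. Then*
$$\|b\|_q\le\sum_{k\ge1}k^{1/q-1}b^*(k)\le C_{d,q}\|f\|_2\|f'\|_2 .$$

**Corollary 3.** *(a) If $u$ is a normalized Laplace eigenfunction on any flat torus of dimension $d\ge3$, with Haar probability measure, then the Fourier coefficients of $|u|^2$ have $\ell^{(d+2)/2}$ norm at most $C_d$.*

*(b) Let $(u_n)$ be bounded in $L^2(\mathbb T^d)$ and satisfy condition $(\mathbf S_r)$ of [AJM], where $1\le r\le d-2$. Then every weak-$*$ limit $\nu$ of $|e^{it\Delta}u_n|^2$ has $\hat\nu\in\ell^q$ for all $q\in\mathcal Q_{d-r}$.*

The corresponding exponents in [Ja, Ai] and [AJM] are $d$ and $d+1-r$.

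**Method.** A *label* is a vector $z=(l,s)\in\mathbb R^d\times\mathbb R$ with $l\neq0$. If $\Phi(x')-\Phi(x)=z$, then $x$ lies on the hyperplane $\Pi_z=\{y:2l\cdot y+|l|^2=s\}$. For finite $A,B\subset\mathbb R^d$ and a set $L$ of $K\geq1$ labels, let
$$e(A,B,L)=\#\{(x,x')\in A\times B:\Phi(x')-\Phi(x)\in L\}.$$
We call these pairs *edges*. Trivially
$$e(A,B,L)\le K\min(|A|,|B|).\tag{2}$$

The exponent $(d+2)/2$ comes from combining $e\le|A||B|$ with an incidence bound of the form $(|A|K)^{d/(d+1)}$. Such a bound fails for degenerate configurations. We handle these by an entropy inequality (§§3–5). Its equality case is rigid enough to permit a count with no logarithmic loss (§6). The argument uses compactness and gives no explicit constants.

## 2. Geometric tools

Implied constants may depend on the dimension and on fixed exponents. A *flat* is an affine subspace. The *cells* of a real polynomial $P$ are the components of $\{P\ne0\}$. We use the following standard results.

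**Polynomial partitioning** [GK]. Given $D\ge1$ and a finitely supported or absolutely continuous probability measure on $\mathbb R^k$, there is a nonzero polynomial of degree at most $D$ whose cells each have mass $O(D^{-k})$.

**Counting cells** [BaBa]. A polynomial of degree at most $D$ on $\mathbb R^k$ has $O(D^k)$ cells. A $j$-flat meets $O(D^j)$ of them. The zero set of a nonzero polynomial of degree $\Delta\geq1$ meets $O(\Delta^{O(1)}D^{k-1})$ of them.

**Szemerédi–Trotter** [ST]. Given $n$ points in the real projective plane, there are $O(n^2/k^3+n/k)$ lines containing at least $k\ge2$ of them.

**Beck's theorem** [Be]. For $r\ge2$ there is $\beta_r\in(0,1)$ such that any $k$ points of $\mathbb R^r$, with fewer than $\beta_rk$ on every hyperplane, span $\gtrsim k^r$ hyperplanes.

We also use Bézout's inequality and two standard facts about an irreducible complex variety $X$. A linear image of $X$ that is not dense lies in a hypersurface of degree at most $\deg X$. The singular locus of $X$ lies in a hypersurface of degree $O(\deg X)$ not containing $X$.

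**Lemma 4.** *Join $x,x'\in\mathbb R^d$ when $\Phi(x')-\Phi(x)\in\pm L$. Every component of this graph has at most $(2K)^{2^d}$ points. The same bound holds for the union of all components not contained in a hyperplane.*

*Proof.* Put $M=2K$. For a linear subspace $V$, let $\Gamma_V(x)$ be the component of $x$ when only edges parallel to $V$ are used. The set $\Gamma_V(x)-x$ depends only on $V$ and the orthogonal projection $\pi_Vx$. We prove two statements by induction on $r=\dim V$:

(i) the points $x$ for which $\Gamma_V(x)-x$ spans $V$ have at most $M^{2^r-1}$ distinct projections to $V$;

(ii) $|\Gamma_V(x)|\le M^{2^r-1}$ for all $x$.

Statement (ii) follows from (i) applied to the span of $\Gamma_V(x)-x$.

For (i), build a chain $0=V_0\subset\dots\subset V_r=V$. Given $V_i\ne V$, some $y\in\Gamma_{V_i}(x)$ has an edge with label $(l,s)$ and $l\in V\setminus V_i$. Put $V_{i+1}=V_i+\mathbb Rl$. Given $(V_i,\pi_{V_i}x)$, there are at most $M^{2^i-1}\cdot M$ choices for $y-x$ and the label. These determine $l\cdot x$, and hence $(V_{i+1},\pi_{V_{i+1}}x)$. Multiplying over $i$ gives (i). Finally take $V=\mathbb R^d$. ∎

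A polynomial with no zero on a finite set divides that set into *classes*, its nonempty intersections with the cells. A flat *splits* a class if it contains some but not all of its points. The next lemma is a polynomial version of the classical cutting lemma.

**Lemma 5.** *Let $\mu,\nu$ be finitely supported probability measures on the points and the hyperplanes of $\mathbb R^k$ respectively, and let $D\ge1$. There is a polynomial of degree at most $D$, with no zero on $\operatorname{supp}\mu$, such that*
$$(\mu\times\nu)\{(x,\Pi):\Pi\text{ splits the class of }x\}\lesssim1/D .$$

*Proof.* Choose $\eta>0$ so that every nonzero distance between a point and a hyperplane of the two supports exceeds $3\eta$. Let $v$ be uniform in the open ball of radius $\eta$, independent of $x\sim\mu$. Partition the law of $x+v$ by a polynomial $Q$ of degree at most $D$.

Let $O_\Pi$ be the union of the cells meeting one of the two hyperplanes at distance $\eta$ from $\Pi$. It has mass $O(1/D)$. By Fubini we can fix $v$ so that $P=Q(\cdot+v)$ has no zero on $\operatorname{supp}\mu$ and $(\mu\times\nu)\{x+v\in O_\Pi\}\lesssim1/D$.

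If $\Pi$ splits the $P$-class of $x$, then the $Q$-cell of $x+v$ has points at distance less than $\eta$ and greater than $\eta$ from $\Pi$. Hence $x+v\in O_\Pi$. ∎

The next lemma is the argument of Elekes and Tóth [ET], applied to prescribed subsets of the hyperplanes. Call a finite set $R$ in a hyperplane of $\mathbb R^d$ *spread* if every $(d-2)$-flat contains fewer than $\beta_{d-1}|R|$ of its points.

**Lemma 6.** *Let $d\ge3$, let $P\subset\mathbb R^d$ have $n$ points, and let $\mathcal H$ be a finite set of hyperplanes. For $\Pi\in\mathcal H$ let $P_\Pi\subset P\cap\Pi$ be spread, with $|P_\Pi|^2\le n$. Then $\sum_\Pi|P_\Pi|\lesssim(n|\mathcal H|)^{d/(d+1)}$.*

*Proof.* Consider the $\Pi$ with $k\le|P_\Pi|<2k$. By Beck's theorem, $P_\Pi$ spans $\gtrsim k^{d-1}$ flats of dimension $d-2$. An affinely independent $(d-2)$-tuple from $P_\Pi$ lies in at most $2k$ of them. So $\gtrsim k^{d-2}$ such tuples each lie in $\gtrsim k$ of these flats, and in at least two.

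Projection from the span of such a tuple maps $\Pi$ to a line in the projective plane containing that many points of the image of $P$. A fixed tuple therefore serves $O(n^2/k^3+n/k)=O(n^2/k^3)$ hyperplanes. There are at most $n^{d-2}$ tuples, so there are $O(n^d/k^{d+1})$ such $\Pi$. Now sum $k\min(|\mathcal H|,n^d/k^{d+1})$ over dyadic $k$. ∎

## 3. A limiting entropy

This section is a self-contained variant of Hrushovski's coarse pseudofinite dimension; compare [BaBr].

Let $\Omega_n$ be nonempty finite sets with uniform probabilities $\mathbb P_n$. Let $N=N_n\to\infty$, with $|\Omega_n|\le N^{O(1)}$. Fix an ultrafilter $\mathcal U$ on $\Omega=\bigsqcup_n\Omega_n$ containing every set $U$ with $\mathbb P_n(U)\to1$.

We write *a.s.* for "on a member of $\mathcal U$". Every statement holds a.s. or fails a.s., and a function with finitely many values is a.s. constant. Moreover,
$$U\in\mathcal U\ \Longrightarrow\ \limsup_n\mathbb P_n(U)>0.\tag{3}$$

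A *variable* is any function on $\Omega$. Relations between variables are understood a.s. All auxiliary sets and maps may depend on $n$, and laws refer to $\mathbb P_n$. Define
$$H(X)=\lim_{\omega\to\mathcal U}\ -\log_{N_n}\mathbb P_n\big(X=X(\omega)\big)\qquad(\omega\in\Omega_n).$$
Put $H(X|Y)=H(X,Y)-H(Y)\geq0$ and $I(X;Y|C)=H(X|C)-H(X|Y,C)$. Call $X$ *$Y$-determined* if $H(X|Y)=0$.

**(E1)** *If $X\in\mathcal S(Y)$ for sets with $|\mathcal S(y)|\le N^s$, then $H(X|Y)\le s$. Conversely, such sets exist whenever $s>H(X|Y)$.*

Write $p(\cdot|\cdot)$ for conditional probabilities. The event that $X\in\mathcal S(Y)$ and $p(X|Y)\le N^{-s-\varepsilon}$ has probability at most $N^{-\varepsilon}$. For the converse take $\mathcal S(y)=\{x:p(x|y)\ge N^{-s}\}$.

**(E2)** *If $X\in\mathcal S(Y,C)$, where $\mathbb P_n(X\in\mathcal S(y,c)\mid C=c)\le N^{-s}$ for all $y,c$, then $I(X;Y|C)\ge s$.*

Indeed, the event that $X\in\mathcal S(Y,C)$ and $p(X|Y,C)\le N^{s-\varepsilon}p(X|C)$ has probability at most $N^{-\varepsilon}$.

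Taking $s=0$ gives $I(X;Y|C)\ge0$. So the usual chain rules and Shannon inequalities hold. By (E1), variables that agree a.s. are interchangeable.

**(E3)** *Suppose $H(X_k|Y)<1/k$ and $U_k\in\mathcal U$ for $k\ge1$. Then there is an integer variable $\kappa$, tending to infinity along $\mathcal U$, such that $\omega\in U_{\kappa(\omega)}$ a.s. and $H(X_\kappa|Y)=0$.*

To see this, shrink $U_k$ so that $X_k\in\mathcal S_k(Y)$ on $U_k$, with $|\mathcal S_k(y)|\le N^{1/k}$. Let $\kappa(\omega)$ be the largest $k\le\log N$ with $\omega\in U_k$. For each $k_0$, a.s. $X_\kappa\in\bigcup_{k_0\le k\le\log N}\mathcal S_k(Y)$. Apply (E1).

For a variable $x$ in $\mathbb R^d$, the *hull* $\langle x|Y\rangle$ is the $Y$-determined flat of least dimension containing $x$. Taking intersections shows that it lies in every $Y$-determined flat containing $x$. We write $\langle x\rangle$ when $Y$ is constant. Note that $F=\langle x|Y,C\rangle$ implies $F=\langle x|F,C\rangle$.

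**Lemma 7.** *Let $F=\langle x|F,C\rangle$, and let $F_1\subset F$ be any flat-valued variable, possibly empty (of dimension $-1$). Then*
$$H(F|F_1,C)\le(\dim F-\dim F_1)\,I(x;F|C).$$
*In particular, $I(x;Y|C)=0$ implies $\langle x|Y,C\rangle=\langle x|C\rangle$.*

*Proof.* Let $s>I(x;F|C)$, and let $\mu_c$ be the law of $x$ given $C=c$. We claim that a.s. $\mu_C(F\setminus F_0)>N^{-s}$ for every flat $F_0\subsetneq F$. Otherwise choose a counterexample $F_0$ as a function of $(F,C)$. Minimality of $F$ gives $x\in F\setminus F_0$, contradicting (E2).

Put $r=\dim F-\dim F_1$, and fix values $c,f_1$ of $C,F_1$. Let $f\supset f_1$ be a flat of dimension $\dim F$ with the claimed property. Then $r$ independent $\mu_c$-points, together with $f_1$, span $f$ with probability at least $N^{-rs}$. So there are at most $N^{rs}$ such flats, and (E1) applies.

For the last assertion take $F=\langle x|Y,C\rangle$ and $F_1=\emptyset$. ∎

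## 4. An incidence inequality and its equality case

Call $(x,F)$ *nondegenerate over $C$* if $F=\langle x|F,C\rangle$ and $F$ contains no $(x,C)$-determined line. Part (a) below is an entropy relative of the incidence bounds in [ET, AS].

**Proposition 8.** *Let $(x,F)$ be nondegenerate over $C$, and let $j=\dim F$.*

*(a) $H(x,F|C)\le(j+1)I(x;F|C)$.*

*(b) If equality holds and $j\ge1$, then $\Sigma=\langle x|C\rangle$ has dimension $j+1$. Moreover, there is $\tau>0$ such that $Q(x)\ne0$ for every $C$-determined polynomial $Q$ of degree at most $N^\tau$ that does not vanish identically on $\Sigma$.*

*Proof.* Put $\Lambda(C)=H(x,F|C)-(j+1)I(x;F|C)$. If $\sigma$ is $(x,C)$-determined, the chain rule gives
$$\Lambda(C,\sigma)=\Lambda(C)-H(\sigma|C)+(j+1)I(\sigma;F|C).\tag{4}$$

(a) We use induction on $j$. The case $j=0$ is trivial. Let $j\ge1$, and note that $j<d$. Fix $t>0$. Choose a generic linear map $\mathbb R^d\to\mathbb R^{j+1}$. It is injective on the countably many values of $x$, sends values of $F$ to hyperplanes, and creates no new incidences.

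For each value of $C$, apply Lemma 5 with $D=N^t$ to the conditional laws of the images of $x$ and $F$. Let $\sigma$ be the class of $x$, regarded as a set of values of $x$. Then $H(\sigma|C)\le(j+1)t$. If $\sigma\subset F$, nondegeneracy forces $\sigma=\{x\}$. Otherwise $F$ splits $\sigma$, and Markov's inequality with (E2) gives $I(\sigma;F|C)\ge t$.

Let $F_1=\langle x|F,C,\sigma\rangle$. If $F_1=F$, then $\sigma\ne\{x\}$, and we replace $C$ by $(C,\sigma)$. This preserves nondegeneracy, does not decrease $\Lambda$, and decreases $I(x;F|C)$ by at least $t$. After finitely many repetitions we therefore reach $j_1=\dim F_1<j$.

At that stage $(x,F_1)$ is nondegenerate over $(C,\sigma)$, and $I(x;F_1|C,\sigma)\le I(x;F|C)$. By induction and Lemma 7,
$$\begin{aligned}H(x,F|C)&\le H(\sigma|C)+H(x,F_1|C,\sigma)+H(F|F_1,C)\\&\le(j+1)t+\big[(j_1+1)+(j-j_1)\big]I(x;F|C).\end{aligned}$$
So the original $\Lambda$ is at most $(j+1)t$. Let $t\to0$.

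(b) By (E3), there is $\varepsilon_0>0$ such that $\langle x|F,C,\sigma\rangle=F$ whenever $H(\sigma|C)<\varepsilon_0$. If such a $\sigma$ is also $(x,C)$-determined, then (a) and (4) give
$$H(\sigma|F,C)\ge\tfrac j{j+1}H(\sigma|C).\tag{5}$$

Among the $C$-determined irreducible complex varieties containing $x$ and having degree $N^{o(1)}$ along $\mathcal U$, choose $X$ of least dimension $a$. We may include $X$ in $C$.

There is $\tau>0$ such that every $C$-determined polynomial of degree at most $N^\tau$ vanishing at $x$ vanishes on $X$. Otherwise (E3) gives a counterexample $Q$ of degree $N^{o(1)}$. By Bézout and (E1), a component of $X\cap\{Q=0\}$ through $x$ then contradicts the minimality of $a$.

For $1\le k\le a$, choose a coordinate projection $\pi$ to $\mathbb C^k$ with $\pi X$ dense. Partition the law of $\pi x\in\mathbb R^k$, given $C$, with degree at most $N^t$, where $0<t<\min(\tau,\varepsilon_0/d)$. By the previous paragraph, $\pi x$ lies in a cell $\sigma$. Hence $H(\sigma|C)=kt$, and (5) gives
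$$H(\sigma|F,C)\ge\tfrac{j}{j+1}kt.\tag{6}$$

Let $F_{\mathbb C}$ be the complexification of $F$. We have $X\not\subset F_{\mathbb C}$. Otherwise the real points of $X$ would span $F$, by minimality of $F$, and $F$ would be $C$-determined. Thus $a_1=\dim(X\cap F_{\mathbb C})<a$.

Take $k=a_1+1$. Then $\pi(X\cap F_{\mathbb C})$ lies in a hypersurface of degree $N^{o(1)}$, so $H(\sigma|F,C)\le a_1t$. By (6), $a_1\ge j$, which means $F_{\mathbb C}\subset X$. Next take $k=a$. Since $\pi F$ meets $O(N^{jt})$ cells, (6) gives $a\le j+1$. Hence $a=j+1$.

The choice of $\tau$ shows that $x$ is a smooth point of $X$. Its affine tangent space $T_xX$ contains $F_{\mathbb C}$. If $X\ne T_xX$, then $F_{\mathbb C}$ is one of at most $\deg X$ components of $X\cap T_xX$. This makes $F$ an $(x,C)$-determined flat, a contradiction. So $X$ is a complex flat, and minimality gives $X=\Sigma_{\mathbb C}$. ∎

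**Corollary 9.** *Let $F=\langle x|F,C\rangle$ have dimension $j$. Let $G\ni x$ be the largest $(x,C)$-determined subflat of $F$, and let $g=\dim G$. Then*
$$H(G,F|C)\le(j+1-g)I(x;F|C).$$

*Proof.* The largest subflat exists because we may take spans. Choose a generic flat $M$ of codimension $g$. It meets $G$ in a single point $y$, and distinct values of $G$ give distinct points. Let $F_0=\langle y|F,C\rangle\subset F\cap M$, of dimension $j_0$.

A $(y,C)$-determined line in $F_0$ would lie in $G\cap M$, which is impossible. So Proposition 8 gives
$$H(G,F_0|C)\le(j_0+1)I(y;F_0|C)\le(j_0+1)I(x;F|C).$$
The span of $G$ and $F_0$ has dimension $g+j_0$. Apply Lemma 7 to it and add the two bounds. ∎

**Lemma 10.** *Let $\ell$ be the line through distinct point variables $x,x'$. Put $p=H(x'|x,\ell)$ and $p'=H(x|x',\ell)$. If $p>0$ and $H(\ell|x')>0$, then*
$$2p-p'\le I(x;x')+H(x')-H(x).$$
*Equality implies $\dim\langle x'\rangle=2$. The same holds conditionally on any $C$.*

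*Proof.* Since $H(x'|\ell)\ge p>0$, the pair $(x',\ell)$ is nondegenerate. Proposition 8(a) reads $H(\ell|x')+2H(x'|\ell)\le H(x')$. Substitute $H(\ell|x')=H(x)-I(x;x')-p'$ and $H(x'|\ell)\geq p$. For equality use Proposition 8(b). ∎

The next lemma will be used twice to exclude equality cases.

**Lemma 11.** *Suppose $I(x;x')=0$. Let $\sigma,\sigma'$ be the classes of $x,x'$ for polynomials of degree $O(N^t)$ depending only on $n$, where $t\ge0$. Suppose that $\Sigma=\langle x|\sigma\rangle$ and $\Sigma'=\langle x'|\sigma'\rangle$ both have dimension $j+1\ge2$. Let $E$ be a variable $j$-dimensional linear subspace, parallel to both flats and orthogonal to $x'-x$. Then*
$$\min\{H(x'|x,E),\,H(x|x',E)\}\le(d-j-1)t.$$

*Proof.* By Lemma 7, $\langle x|\sigma,x'\rangle=\Sigma$, and symmetrically. Let $V,V'$ be the direction spaces of $\Sigma,\Sigma'$. If $V\ne V'$, then $E=V\cap V'$ is $(\sigma,x')$-determined. Since $x\in x'+E^\perp$, this forces $\Sigma\subset x'+E^\perp$, contradicting $0\neq E\subset V$. Hence $V=V'$, and $H(V)\le I(x;x')=0$.

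Let $v,v'$ be the orthogonal projections of $x,x'$ to $V$. Then $x$ is $(v,\sigma)$-determined, and $v+V^\perp$ meets $O(N^{(d-j-1)t})$ cells. So $H(x|v)\le(d-j-1)t$, and likewise for $H(x'|v')$.

Any $x'$-determined flat in $V$ containing $v$ contains the projection of $\Sigma$, which is all of $V$. Thus $v\ne v'$, and the line $\ell$ through them is not $v'$-determined. By symmetry it is not $v$-determined.

Since $I(v;v')=0$, adding the two versions of Lemma 10 shows that $H(v'|v,\ell)$ and $H(v|v',\ell)$ cannot both be positive. Suppose the first vanishes. As $\ell=v+(V\cap E^\perp)$ is $(x,E)$-determined, so is $v'$. Hence $H(x'|x,E)\le H(x'|v')$. The other case is symmetric. ∎

## 5. The entropy inequality on the paraboloid

Let $x\ne x'$ be variables in $\mathbb R^d$. Put $l=x'-x$, $z=\Phi(x')-\Phi(x)$, $\Pi=\Pi_z$ and $\Pi'=\Pi+l$. Write
$$h=H(x'|x),\quad h'=H(x|x'),\quad I=I(x;z),\quad I'=I(x';z),\quad J=I(x;x'),$$
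and set $S=h+h'$ and $T=(I+I')/2$. Any two of $x,x',z$ determine the third, so
$$H(z)=h+I=h'+I',\qquad H(x')-H(x)=I'-I.\tag{7}$$

**Proposition 12.** *(a) For $d\ge2$ we have $S\le dT$. Equivalently,*
$$H(x,x')\le\tfrac12H(x)+\tfrac12H(x')+\tfrac d{d+2}H(z).\tag{8}$$
*This also holds conditionally on any variable.*

*(b) Suppose $d\ge3$ and $S=dT>0$. Then $I=I'$, $J=0$ and $\langle x|z\rangle=\Pi$. The pair $(x,\Pi)$ is nondegenerate, and $H(x,\Pi)=d\,I(x;\Pi)=dI$. The same holds for $(x',\Pi')$.*

*Proof.* We use induction on $d$, suppressing the conditioning variable in (a). We may assume $S>2T$. By (7), this means $h>I'$ and $h'>I$.

The induction hypothesis is used as follows. Let $W\ni l$ be a $z$-determined linear subspace of dimension at most $c$, where $2\le c<d$. Condition on $W$ and on the common projection of $x,x'$ to $W^\perp$, and embed $W$ isometrically in $\mathbb R^c$. That projection is a function of $(x,W)$ and also of $(x',W)$. Therefore
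$$H(x'|x,W)+H(x|x',W)\le\tfrac c2\big[I(x;z|W)+I(x';z|W)\big]\le cT.\tag{9}$$

Now let $F=\langle x|z\rangle\subset\Pi$ and $F'=F+l=\langle x'|z\rangle$, of dimension $j$. If $j=0$, then $I=H(x)\ge h'$, which we have excluded. Let $W$ be the orthogonal complement of the direction of $F$, so that $c=\dim W=d-j$ lies between $1$ and $d-1$. Put
$$m=H(x'|x,W),\qquad m'=H(x|x',W).$$

Let $G\subset F$ and $G'\subset F'$ be given by Corollary 9, with dimensions $g,g'$. We have $h=H(F|x)+m\le H(F|G)+m$. Also $h'\le H(G)$, because $x$ is the point of $G$ nearest to $x'$. Thus
$$S\le(j+1-g)I+m.\tag{10}$$
When $g=0$, we have more precisely
$$S=H(x,F)+m-J\le(j+1)I+m-J.\tag{11}$$
The primed versions hold as well.

**Case $c\ge2$.** Averaging (10) with its primed version and using (9) gives $S\le(d+1-c/2)T\le dT$.

Suppose equality holds. If $I=0$ or $I'=0$, Lemma 7 gives $H(W)=0$, and then (9) gives $S\le cT<dT$. So $I,I'>0$. Equality now forces $c=2$, $g=g'=0$, and equality throughout (9).

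By (11) and its primed version, $J=0$, and both $(x,F)$ and $(x',F')$ give equality in Proposition 8. So $\langle x\rangle\supset F$ and $\langle x'\rangle\supset F'$ have dimension $j+1$. Lemma 11, with constant polynomials, $t=0$ and $E=W^\perp$, gives $\min(m,m')=0$.

On the other hand, equality in (9) gives $m+m'=I+I'$ and $H(z|W)=m+I=m'+I'$. Hence $m=I'>0$ and $m'=I>0$. This contradiction shows that $S<dT$ in this case.

**Case $c=1$.** Now $F=\Pi$ and $F'=\Pi'$. Since $(\Pi,x')$ determines $z$,
$$m\le H(z|\Pi)=I'-I(\Pi;x'),\qquad\text{and likewise}\quad m'\le I-I(\Pi';x).\tag{12}$$
The line $\ell$ through $x,x'$ therefore has $H(\ell|x)=h-m>0$ and $H(\ell|x')=h'-m'>0$.

By symmetry assume $\delta=I'-I\ge0$. Lemma 10 gives
$$m>0\ \Rightarrow\ 2m-m'\le J+\delta,\qquad m'>0\ \Rightarrow\ 2m'-m\le J-\delta.\tag{13}$$
If both $m,m'$ are positive, then $m\le J+\delta/3$. If $m>0=m'$, then $m\le(J+\delta)/2$. In every case $m\le J+\delta/2$. Now (10)–(12) give
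$$S\le dI+\delta/2\quad(g=0),\qquad S\le dI+\delta-I(\Pi;x')\quad(g\ge1).\tag{14}$$
Since $dT=dI+d\delta/2$, this proves (a).

Suppose $d\ge3$ and $S=dT>0$. Then $\delta=0$, so the last bounds also hold with primes exchanged. In particular $m,m'\le J$.

Suppose first that $g,g'\ge1$. The primed version of (14) gives $I(\Pi';x)=0$. Let $\theta$ be a unit normal to $\Pi'$, chosen as a function of $\Pi'$. By Lemma 7, $\langle\theta\rangle=\langle\theta|x\rangle$, and this flat lies in the orthogonal complement of the direction of $G$. Its linear span is thus a proper subspace of entropy zero containing $l$. Then (9) gives $S\le(d-1)T$, a contradiction.

We may therefore assume $g=0$. By (11), $m=J$ and $H(x,\Pi)=d\,I(x;\Pi)=dI$. Proposition 8(b) gives $\langle x\rangle=\mathbb R^d$.

If $J>0$, the first inequality of (13) forces $m'=J$. The second is then an equality, and Lemma 10 gives $\dim\langle x\rangle=2$, a contradiction. Hence $J=m=m'=0$. The primed versions of (10) and (11) now give $g'=0$ and $H(x',\Pi')=d\,I(x';\Pi')=dI$. ∎

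## 6. Counting edges

In this section $\gamma=d/(d+2)$.

**Proposition 13.** *For $d\ge2$ and $\varepsilon>0$, we have $e(A,B,L)\lesssim_\varepsilon(|A||B|)^{1/2}K^{\gamma+\varepsilon}$.*

*Proof.* By Lemma 4 and Cauchy–Schwarz over the components, we may assume $|A|,|B|\le(2K)^{2^d}$. Suppose the estimate fails along a sequence, with ratio tending to infinity. By (2), $K\to\infty$. Let $\Omega_n$ be the set of edges $(x,x')$ and let $N=K$. Then $H(x,x')=\lim_{\mathcal U}\log_N|\Omega_n|$. By (E1), this exceeds the right side of (8) by at least $\varepsilon$, a contradiction. ∎

**Proposition 14.** *For $d\ge3$ there is $\varepsilon>0$ such that, uniformly for $|\alpha-\frac12|,|\beta-\frac12|\le\varepsilon$,*
$$e(A,B,L)\lesssim(|A||B|)^{1/2}K^{\gamma-\varepsilon}+|A|^\alpha|B|^\beta K^{\gamma(2-\alpha-\beta)}.\tag{15}$$

*Proof.* **Step 1: a counterexample gives equality.** Apply Proposition 13 in dimension $d-1$ to each component of Lemma 4 that lies in a hyperplane. Since $(d-1)/(d+1)<\gamma$, Cauchy–Schwarz bounds their total contribution by the first term of (15), for small $\varepsilon$. So we may assume $|A|,|B|\le(2K)^{2^d}$.

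Suppose the proposition is false. For each $n$, choose $A,B,L,\alpha,\beta$ violating (15) with $\varepsilon=1/n$ and constant $n$. By symmetry assume $|A|\le|B|$. By (2), $K\to\infty$. Let $\Omega_n$ be the set of edges and let $N=K$. Pass to a subsequence along which $\log_N|A|$, $\log_N|B|$ and $\log_N|\Omega_n|$ converge.

The first term of (15) forces equality in (8). It also forces $H(x)=\lim\log_N|A|$, $H(x')=\lim\log_N|B|$ and $H(z)=1$. So Proposition 12(b) applies. Replace $N$ by a fixed power of itself so that $I=I'=2$. Then
$$H(x)=H(x')=d,\qquad H(x,\Pi)=2d,\qquad H(z)=H(\Pi)=H(\Pi')=d+2.$$
In particular, each of $z,\Pi,\Pi'$ is determined by each of the others. Also $|B|=N^{d+o(1)}$ and $|\Omega_n|=N^{2d+o(1)}$.

We will find $U\in\mathcal U$ such that $|U\cap\Omega_n|$ is at most a constant times the second term of (15). Then $\mathbb P_n(U)\to0$, contradicting (3).

**Step 2: hyperplanes remain spanned within small classes.** Let $\mu$ be the average of the law of $x$ and the uniform measure on $A$. Let $\nu$ be the average of the law of $\Pi$ and the law of $\Pi_\zeta$ for $\zeta$ uniform in $L$. Apply Lemma 5 for each $D=1,2,4,\dots$.

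For $t\ge0$, let $P_t$ be the product of the resulting polynomials with $D\le N^t$. It has degree at most $2N^t$. Let $\sigma_t\subset A$ be the class of $x$. These partitions are nested, and refinement preserves the bound of Lemma 5. Define $P'_t$ and $\sigma'_t$ in the same way from $B,x',\Pi'$.

For $t<1$ we have $H(\sigma_t)\le dt<H(x)$, so $\sigma_t\neq\{x\}$. As in the proof of Proposition 8(a), $\Pi$ splits $\sigma_t$ and $I(\sigma_t;\Pi)\ge t$. If also $\langle x|z,\sigma_t\rangle=\Pi$, then (4) and Proposition 8(a) give $d\,I(\sigma_t;\Pi)\le H(\sigma_t)$. In that case
$$H(\sigma_t)=dt,\qquad I(\sigma_t;\Pi)=t.\tag{16}$$

*Claim: $\langle x|z,\sigma_t\rangle=\Pi$ and $\langle x'|z,\sigma'_t\rangle=\Pi'$ for $0\le t<\frac{d-2}{d-1}$.*

Suppose not, and let $s<\frac{d-2}{d-1}$ be the infimum of the $t$ at which either equality fails. Then (16) and its primed version hold for $t<s$. They also hold at $s$. This is trivial if $s=0$, and otherwise follows from $H(\sigma_s|\sigma_t)\le d(s-t)$.

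The hulls decrease with $t$, so both are constant on some interval $(s,s+\eta)$. For $t>s$ we have $H(\sigma_t|\sigma_s)\le d(t-s)$. Letting $t\downarrow s$ shows that the first constant hull is already $(z,\sigma_s)$-determined, and similarly for the second. So one of the two equalities fails at $s$ itself. In particular $s>0$.

Given $z$, the pair $(\sigma_s,\sigma'_s)$ is determined by the cell of $x$ for the restriction of $P_s(\cdot)P'_s(\cdot+l)$ to $\Pi$. Hence
$$H(\sigma_s,\sigma'_s|z)\le(d-1)s=H(\sigma_s|z)=H(\sigma'_s|z).$$
So $\sigma_s$ and $\sigma'_s$ determine each other given $z$. Writing $F_1=\langle x|z,\sigma_s\rangle$, we obtain $\langle x'|z,\sigma'_s\rangle=F_1+l$.

Let $E$ be the common direction of these flats and $j=\dim E$. Then $j\le d-2$. Also $j\ge1$, because $H(x|z,\sigma_s)=d-2-(d-1)s>0$. The chain rule gives
$$d(2-s)=H(x,\Pi|\sigma_s)=H(x,F_1|\sigma_s)+H(\Pi|x,F_1).$$
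By Proposition 8(a), the first summand is at most
$$(j+1)I(x;F_1|\sigma_s)\le(j+1)(2-s).$$
By Lemma 7 over $\sigma_t$, with $t\uparrow s$, the second is at most $(d-1-j)(2-s)$. All these bounds are therefore equalities, and the same holds with primes.

Proposition 8(b) now shows that $\langle x|\sigma_s\rangle\supset F_1$ and $\langle x'|\sigma'_s\rangle\supset F_1+l$ have dimension $j+1$. Moreover,
$$H(x'|x,E)=H(x|x',E)=(d-1-j)(2-s).$$
Lemma 11 gives $2-s\le s$, which contradicts $s<1$. The claim is proved.

**Step 3: incidences without loss.** Fix $t=\frac{d-3}{d-2}$ and write $\sigma=\sigma_t$. By the claim, (16) holds, so
$$H(x|\sigma)-2H(x|\sigma,\Pi)=d-dt-2\big(d-2-(d-1)t\big)=1.$$
By (E1), a.s. $x$ lies in a subset of $\sigma\cap\Pi$ that depends only on $(\sigma,\Pi)$ and has at most $|\sigma|^{1/2}$ points.

While this subset is nonempty and not spread, delete its points on a $(d-2)$-flat containing at least a fraction $\beta_{d-1}$ of it. There are $O(\log N)$ deletions. If $x$ were a.s. deleted, it would lie in a $(\sigma,\Pi)$-determined $(d-2)$-flat, contrary to the claim.

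So there is $U_1\in\mathcal U$ on which $\Pi$ splits $\sigma$ and $x$ lies in a spread set $P_{\sigma,\Pi}\subset\sigma\cap\Pi$ with $|P_{\sigma,\Pi}|^2\le|\sigma|$.

The *multiplicity* of a hyperplane is the number of $\zeta\in L$ for which $\Pi_\zeta$ equals it. For dyadic $w$, let $K_{\sigma,w}$ count the hyperplanes of multiplicity in $[w,2w)$ that split $\sigma$. By Lemma 5,
$$\sum_\sigma|\sigma|K_{\sigma,w}\lesssim\frac{|A|K}{wN^t}.$$
There are $O(N^{dt})$ classes. By Lemma 6 and Hölder's inequality, the number of pairs $(x,\Pi)$ arising from $U_1\cap\Omega_n$ with multiplicity in $[w,2w)$ is
$$\lesssim\sum_\sigma\big(|\sigma|K_{\sigma,w}\big)^{d/(d+1)}\lesssim\big(|A|K/w\big)^{d/(d+1)}.$$

For an edge, let $r$ be the number of points of $A\cup B$ on the line through $x,x'$. This line is the normal to $\Pi$ at $x$. So a pair $(x,\Pi)$ as above accounts for at most $\min(r,2w)$ edges. Summing over $w$, the number of edges in $U_1\cap\Omega_n$ with $R\le r<2R$ is
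$$\lesssim R^{1/(d+1)}(|A|K)^{d/(d+1)}.\tag{17}$$

**Step 4: rich lines.** Apply Proposition 8(b) to $(x,\Pi)$, obtaining $\tau>0$. For each dyadic $D\le N^\tau/2$, partition $A\cup B$ by a polynomial $Q_D$ of degree at most $D$. Their product has degree at most $N^\tau$, so a.s. none of them vanishes at $x$. Restrict to such edges.

Consider a line with $r\ge8D$ points of $A\cup B$ on which $Q_D$ does not vanish identically. At least $r-D$ of these points lie in at most $D+1$ cells. So the line carries $\gtrsim r^2/D$ pairs of distinct points sharing a cell. There are $O(|B|^2D^{-d})$ such pairs in total. The number of edges with $r\ge8D$ is therefore $O(|B|^2D^{1-d})$.

For the largest $D$ this is $o(|\Omega_n|)$, so we may discard those edges. Since $d\ge3$, we obtain $U\in\mathcal U$, with $U\subset U_1$, in which the number of edges with $R\le r<2R$ is
$$\lesssim|B|^2R^{-2}\tag{18}$$
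for every dyadic $R$. For $R<8$ this bound is trivial.

**Step 5: conclusion.** Define $\theta$ by $(1-\theta)\frac d{d+1}+2\theta=\alpha+\beta$, and put
$$\rho=(1-\theta)\tfrac d{d+1}=\gamma(2-\alpha-\beta).$$
As $n\to\infty$, we have $\theta\to\frac1{d+2}$ and $\rho\to\gamma>\frac12$.

Take the geometric mean of (17) and (18) with weights $1-\theta$ and $\theta$. The exponent of $R$ tends to $-\frac1{d+2}$, so the sum over dyadic $R$ is uniformly bounded for large $n$. Hence
$$|U\cap\Omega_n|\lesssim|A|^\rho|B|^{2\theta}K^\rho\le|A|^\alpha|B|^\beta K^{\gamma(2-\alpha-\beta)}.$$
The last step uses $\rho\ge\alpha$, $\rho+2\theta=\alpha+\beta$ and $|A|\le|B|$. This is the contradiction sought in Step 1. ∎

## 7. Proofs of the main results

**Proof of Theorem 2.** Let $\Theta=\sum_k k^{1/q-1}b^*(k)$. Monotonicity gives $k^{1/q}b^*(k)\le\Theta$. Hence
$$\|b\|_q^q=\sum_k\big(k^{1/q}b^*(k)\big)^{q-1}k^{1/q-1}b^*(k)\le\Theta^q.$$

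To bound $\Theta$, we may assume that $f,f'$ are nonnegative and finitely supported. Since $b(0)\le\|f\|_2\|f'\|_2$, we may omit $z=0$. Put $\gamma=1-1/q$, which agrees with §6 when $d\ge3$.

Order the supports of $f,f',b$ by decreasing value. Let $A_i,B_i,L_i$ be the respective blocks with ranks in $[2^i,2^{i+1})$. Put $f_i=2^{i/2}\max_{A_i}f$ and $f'_j=2^{j/2}\max_{B_j}f'$. Then $\sum f_i^2\lesssim\|f\|_2^2$, likewise for $f'$, and
$$\Theta\le\sum_{i,j,k}f_if'_jw_{ijk},\qquad w_{ijk}=2^{-i/2-j/2-\gamma k}e(A_i,B_j,L_k).$$

For $d\ge3$, use Proposition 14 with the best choice of $\alpha,\beta\in\{\frac12-\varepsilon,\frac12+\varepsilon\}$. This gives
$$w_{ijk}\lesssim2^{-\varepsilon k}+2^{-\varepsilon|i-\gamma k|-\varepsilon|j-\gamma k|}.$$
For $d=2$ we have $\gamma>\frac12$, and Proposition 13 gives this bound with only the first term.

By (2), also $w_{ijk}\le2^{k-|i-j|/2}$. A weighted geometric mean shows that
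$$\min\big(2^{-\varepsilon k},2^{k-|i-j|/2}\big)\le2^{-\varepsilon'(k+|i-j|)}$$
for some $\varepsilon'>0$. Hence $\sum_kw_{ijk}\lesssim2^{-\varepsilon''|i-j|}$ for some $\varepsilon''>0$. Young's convolution inequality finishes the proof. ∎

**Proof of Theorem 1.** With $f=\overline{\hat u}$ and $f'=\hat u$, we have $b_u(l,s)=b(l,-s)$. So Theorem 2 gives sufficiency for $d\ge2$. For $d=1$, a label determines its pair $(x,x')$, so $\|b_u\|_2^2\le2\|u\|_2^4$.

For necessity take $\hat u=M^{-d/2}\mathbf 1_{\{1,\dots,M\}^d}$. Then $b_u\ge0$ has sum $M^d$ and is supported on $O(M^{d+2})$ points. Hölder's inequality gives $\|b_u\|_q\gtrsim M^{(d+2)/q-2}$ for $q\geq1$. Thus $q\ge(d+2)/2$ is necessary.

For $d=1$, there are $M^2-M$ coefficients equal to $1/M$, which forces $q\ge2$.

For $d=2$, the quantity $M^4\|b_u\|_2^2$ is at least the number of rectangles with vertices in $\{1,\dots,M\}^2$. Count those with sides parallel to $v$ and $v^\perp$, for primitive $v$ with $|v|\le M/10$. This gives
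$$\|b_u\|_2^2\gtrsim M^{-2}\sum_v(M/|v|)^2\gtrsim\log M,$$
the classical failure at $q=2$. ∎

**Proof of Corollary 3.** For (a), apply Theorem 2 on the dual lattice. All frequencies have the same length, so $b(l,0)$ is the $l$-th Fourier coefficient of $|u|^2$.

For (b) we use the structure theorem of Anantharaman and Macià [AM], in the form recorded in [AJM, §3]. After diagonalizing the density matrices there, it states that under $(\mathbf S_r)$
$$\nu=\sum_i\lambda_i|e^{it\Delta}v_i|^2,\qquad\lambda_i\ge0,\quad\sum_i\lambda_i<\infty,\quad\|v_i\|_2=1,$$
where each $\hat v_i$ is supported in a sublattice of rank at most $d-r$. Embed that sublattice isometrically in $\mathbb R^{d-r}$, apply Theorem 2, and sum over $i$. ∎
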